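\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\e}{\varepsilon}
\def\co{\operatorname{co}}
\def\dist{\operatorname{dist}}
\def\re{\operatorname{Re}}

\title[Banach envelopes and $K$-spaces]{Banach envelopes and the geometry of
$K$-spaces: $\ell_\infty$, von Neumann algebras and $H^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\bigskip

\begin{abstract}
We answer a question of Kalton from 1978 by proving that $\ell_\infty$ is not
isomorphic to the Banach envelope of any non-locally convex quasi-Banach space
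with separating dual. The same holds for every von Neumann algebra, for
$H^\infty$ and for all their quotients. We also show that convexity is
Hyers--Ulam stable only on finite dimensional sets.
\end{abstract}

\maketitle

\section*{Introduction}

Our subject is the gap between approximate and true convexity in infinite
dimensions, mainly for the unit balls of quasi-Banach spaces. The convex hull
of the unit ball of such a space $X$ generates a Banach space $\co X$, its
Banach envelope. Let us call a Banach space a \emph{proper envelope} if it is
isomorphic to $\co X$ for some quasi-Banach space $X$ which has separating dual
and is not locally convex. The model is $\ell_1=\co\ell_p$, with $0<p<1$.

Kalton proved in \cite{K78} that no B-convex space is a proper envelope, and he
asked what happens with $c_0$ and $\ell_\infty$ (see also
\cite[Section 6]{CCP}). In \cite{K86} he showed that $c_0$ is a proper
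envelope. Cabello S\'anchez, Castillo and Papini \cite{CCP} then found that the
isomorphism can have distortion arbitrarily close to $1$, but cannot be an
isometry. Finite dimensional spaces whose envelope is close to
$\ell_\infty^n$ were studied by Kalton and Litvak \cite{KL}. To the best of our
knowledge the question for $\ell_\infty$ has remained open.

We prove that $\ell_\infty$, unlike $c_0$, is \emph{not} a proper envelope. More
generally, let $E$ be a von Neumann algebra, or $H^\infty$, or a quotient of one
of them. Then an operator from a quasi-Banach space into $E$ is onto as soon as
its adjoint is bounded below. It follows that any set of atoms which represents
the vectors of $E$ with summable coefficients also represents them with
geometrically decreasing ones. Vershynin \cite{V} proved this for B-convex
spaces and asked whether it can happen elsewhere.

The paper is arranged as follows. In Section 1 we state the main theorem and
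attach to each operator a Banach space, its defect, which vanishes only if the
operator is onto. In Section 2 we use the stability of affinity in $K$-spaces,
established in \cite{CCP}, to show that the defect of an envelope map into a
$K$-space has no smooth points. Section 3 contains a version of Phillips' lemma
for gauges that are not convex. With its help we prove that the defect is
reflexive, and therefore zero, for von Neumann algebras (Section 4) and for
$H^\infty$ (Section 5). The reader interested only in $\ell_\infty$ may stop
after Lemma~\ref{vnD}. Section 6 shows that the Grothendieck property, which all
these spaces share, does not explain the result.

Section 7 is independent of the rest and settles the problems left open in
\cite{CCP}. There we show that every infinite dimensional convex set carries an
approximately convex function at infinite distance from the convex ones, and
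that the uniform boundedness theorems of that paper hold on all convex sets.

\section{Envelopes and the defect of an operator}

Operators are bounded and linear, and $B_X$ is the closed unit ball of $X$.
Complex spaces are regarded as real ones, which does not change their envelopes.
We refer to \cite{KPR} for quasi-Banach spaces. The canonical map
$\delta:X\to\co X$ has isometric adjoint, and it is one to one when $X^*$
separates points. If it is also onto, then $X$ is locally convex by the open
mapping theorem. So the last assertion of our main result follows from the first.

\begin{theorem}\label{main}
Let $E$ be a Banach space isomorphic to a quotient of a von Neumann algebra or
of $H^\infty$. If $X$ is a quasi-Banach space and $T:X\to E$ is an operator
whose adjoint is bounded below, then $T$ is onto. In particular, $E$ is not a
proper envelope.
\end{theorem}

Quotients are meant in the sense of Banach spaces. Thus the Theorem covers
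$\ell_\infty$, all injective Banach spaces, $\ell_\infty/c_0$, $B(\ell_2)$, the
Calkin algebra and $L_\infty/H^\infty$. Before starting the proof we derive the
consequence announced above. In the language of \cite{V}, it says that every
absolutely representing system in $E$ is quick.

\begin{corollary}
Let $E$ be as in Theorem~\ref{main} and let $D\subset B_E$ be a set whose closed
absolutely convex hull has nonempty interior. Then there are $C>0$ and
$0<\theta<1$ such that each $y\in E$ can be written as
$$
y=\sum_{j=1}^\infty t_jd_j,\qquad d_j\in D,\quad |t_j|\leq C\theta^j\|y\|.
$$
\end{corollary}

\begin{proof}
The adjoint of the natural operator $\ell_{1/2}(D)\to E$ is bounded below, so
the operator is onto and open. Arranging the coefficients by decreasing modulus,
we find $M$ such that each $y\in B_E$ is a sum $\sum_jt_jd_j$ with
$|t_j|\leq M/j^2$. If $m\geq 2M$, the first $m$ terms approximate $y$ within
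$1/2$. Now repeat with the remainder, and so on.
\end{proof}

It is enough to prove Theorem~\ref{main} for von Neumann algebras and $H^\infty$
themselves. Indeed, let $Q:Y\to E$ be a surjective operator, where $Y$ is a
Banach space, and put
$$
X'=\{(x,y)\in X\oplus_\infty Y:Tx=Qy\},\qquad T'(x,y)=y.
$$
Let $\ell\in Y^*$ satisfy $\|T'^*\ell\|\leq1$. Its restriction to $\ker Q$ has
norm at most $1$, so $\ell=\ell_1+Q^*\ell_2$ with $\|\ell_1\|\leq1$. There is
$C\geq1$ such that for each $x\in B_X$ we have $Tx=Qy$ for some $y\in CB_Y$, and
then $|\ell_2(Tx)|\leq2C$. This bounds $\|\ell_2\|$, and hence $\|\ell\|$. So
$T'^*$ is bounded below, and if $T'$ is onto then so is $T$.

Now let $T:X\to E$ be any operator from a quasi-Banach space to a Banach space.
Fix $\Delta>1$ such that $\|x+x'\|\leq\Delta(\|x\|+\|x'\|)$ in $X$ and consider
the gauges
$$
k_n(y)=\inf\{\|y-Tx\|+\Delta^{-n}\|x\|:x\in X\}\qquad(y\in E,\ n\in\N).
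$$
They are absolutely homogeneous and $1$-Lipschitz, and they decrease with $n$.
They tend pointwise to zero if $T$ has dense range, which is the case when $T^*$
is bounded below. They need not be convex, but
\begin{equation}\label{sub}
k_{n+m}(y_1+\dots+y_m)\leq k_n(y_1)+\dots+k_n(y_m).
\end{equation}

Fix a free ultrafilter $\U$ on $\N$ and let $E_\U$ be the corresponding
ultrapower. We write $y=[y_i]$ for its elements, and `for most $i$' means `for
all $i$ in a member of $\U$'. The \emph{defect} of $T$ is the Banach space
$$
W=E_\U\big/\,\overline{\{[Tx_i]:(x_i)\text{ bounded in }X\}},
$$
and $\pi:E_\U\to W$ is the quotient map.

\begin{lemma}\label{defect}
\begin{itemize}
\item[(a)] $\|\pi y\|=\inf_n\lim_\U k_n(y_i)$ for all $y=[y_i]$ in $E_\U$.
\item[(b)] If $W=0$, then $T$ is onto.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $(x_i)$ is bounded by $M$, then
$\lim_\U k_n(y_i)\leq\|y-[Tx_i]\|+\Delta^{-n}M$. Conversely, if
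$\lim_\U k_n(y_i)<r$, then for most $i$ there is $x_i$ with
$\|x_i\|\leq\Delta^nr$ and $\|y_i-Tx_i\|\leq r$, whence $\|\pi y\|\leq r$.

(b) If for each $i$ there were $y_i\in B_E$ with $k_i(y_i)>1/2$, then (a) would
give $\|\pi[y_i]\|\geq1/2$. So $k_n\leq\frac12\|\cdot\|$ for some $n$. Thus for
every $y\in E$ there is $x$ with $\|y-Tx\|\leq\frac23\|y\|$ and
$\|x\|\leq\Delta^n\|y\|$. By iteration $y=\sum_jTx_j$, where $\|x_j\|$ decays
geometrically. The series $\sum_jx_j$ converges in $X$ by the Aoki--Rolewicz
theorem.
\end{proof}

\section{Smooth points and the stability of affinity}

A homogeneous function $f:E\to\R$ is quasi-linear if there is a constant $Q$ such
that $|f(x+y)-f(x)-f(y)|\leq Q(\|x\|+\|y\|)$ for all $x,y$. The Banach space $E$
is a $K$-space if for every such $f$ there is a linear map $\ell:E\to\R$ with
$f-\ell$ bounded on $B_E$. A function $f$ on a convex set is $\e$-affine if
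$$
|f(tx+(1-t)y)-tf(x)-(1-t)f(y)|\leq\e\qquad(0\leq t\leq1).
$$
We shall use \cite[Proposition 4]{CCP}: if $E$ is a $K$-space, there is a
constant $A$ such that every $\e$-affine function on $B_E$ is uniformly within
$A\e$ of an affine function.

\begin{proposition}\label{smooth}
Suppose $E$ is a $K$-space and $T^*$ is bounded below. Then the norm of $W$ is
not G\^ateaux differentiable at any point of the unit sphere. Hence $T$ is onto
if $W$ is reflexive.
\end{proposition}

\begin{proof}
The norm of a reflexive space is differentiable on a dense set \cite{Ph}, so the
second assertion follows from the first and Lemma~\ref{defect}(b).

Assume that $\|\pi w\|=1$ and that the norm is G\^ateaux differentiable at
$\pi w$, where $w=[w_i]$. Then
$$
\varphi(y)=\inf_{m\in\N}m\bigl(\|\pi(w+y/m)\|-1\bigr)
$$
is a linear functional of norm one on $E_\U$ which vanishes on $\ker\pi$. We are
going to approximate it by functionals coming from $E^*$. Put
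$$
g_{n,i}(z)=\min_{1\leq m\leq n}m\bigl(k_n(w_i+z/m)-1\bigr)\qquad(z\in E).
$$
These functions are $1$-Lipschitz and decrease with $n$. By
Lemma~\ref{defect}(a), the functions $g_n(y)=\lim_\U g_{n,i}(y_i)$ decrease
pointwise to $\varphi$ on $E_\U$.

The convergence is in fact uniform on the ball. Fix $\e>0$ and consider the
decreasing sets
$$
I_n=\{i:g_{n,i}(z)+g_{n,i}(-z)>\e\text{ for some }z\in B_E\}.
$$
Suppose all of them belong to $\U$. For $i\in I_1$ let $n(i)$ be the largest
$n\leq i$ such that $i\in I_n$, and let $y_i\in B_E$ be a point showing that
$i\in I_{n(i)}$. For each fixed $n$ we have $n(i)\geq n$ for most $i$, so
$y=[y_i]$ satisfies $g_n(y)+g_n(-y)\geq\e$. In the limit
$\varphi(y)+\varphi(-y)\geq\e$, which is absurd. So we can fix $n$ with
$I_n\notin\U$, and then
$$
\varphi(y)\leq g_n(y)\leq\e-g_n(-y)\leq\varphi(y)+\e\qquad(\|y\|\leq1).
$$

In particular $g_n$ is $\e$-affine on the ball of $E_\U$. Hence $g_{n,i}$ is
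$2\e$-affine on $B_E$ for most $i$, since triples $(x_i,y_i,t_i)$ violating this
would give a violation for $g_n$ in the ultralimit. For these $i$ there is an
affine function $a_i$ within $2A\e$ of $g_{n,i}$ on $B_E$. It is bounded, so
$a_i-a_i(0)$ is the restriction of some $\ell_i\in E^*$, and $\ell_i$ is within
$4A\e$ of $g_{n,i}-g_{n,i}(0)$ on $B_E$. With $\e'=(4A+1)\e$ we obtain
$$
\bigl|\lim_\U\ell_i(y_i)-\varphi(y)\bigr|\leq\e'\|y\|\qquad(y\in E_\U).
$$
Since $\|\varphi\|=1$, this gives $\lim_\U\|\ell_i\|\geq1-\e'$. Since $\varphi$
vanishes at $[Tx_i]$ whenever $x_i\in B_X$, it also gives
$\lim_\U\|T^*\ell_i\|\leq\e'\|T\|$. As $\e$ was arbitrary, $T^*$ is not bounded
below.
\end{proof}

\section{A Phillips lemma without convexity}

We need a way of proving that $W$ is reflexive. For operators with dense range
from a \emph{Banach} space into $\ell_\infty$ one can work with the adjoint, as
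in the theory of tauberian operators on $L_1$; see \cite{GM,JNST}. In our
situation the adjoint is already bounded below and has nothing more to tell. The
next Lemma replaces duality by averages of almost disjoint sets, a device
familiar from Whitley's proof \cite{Wh} that $c_0$ is uncomplemented in
$\ell_\infty$.

\begin{lemma}\label{phillips}
If $T$ has dense range, then $k_m(Se_m)\to0$ for every operator
$S:\ell_\infty\to E$.
\end{lemma}

\begin{proof}
Otherwise $k_m(Se_m)>\e>0$ for all $m$ in an infinite set. Identify this set
with the tree of finite sequences of positive integers. Then, for each $n$, we
have $k_n(Se_s)>\e$ for all but finitely many nodes $s$. If $s$ is a node or an
infinite branch, let $u_s\in\ell_\infty$ be the indicator of the set of its
finite initial segments (including $s$, if it is a node).

The sets $F_n=\{\beta\in\N^\N:k_n(Su_\beta)\leq\e/4\}$ cover $\N^\N$. By Baire's
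theorem one of them is somewhere dense. So there are $n$ and a node $s_0$ such
that every node extending $s_0$ lies on a branch belonging to $F_n$.

Fix $m\geq4\|S\|/\e$. Let $s$ be $s_0$ or an extension of it, and choose
$\beta_1,\dots,\beta_m\in F_n$ passing through $m$ different immediate successors
of $s$. These branches are disjoint beyond $s$, so
$\|u_s-\frac1m\sum_ju_{\beta_j}\|=1/m$. By (\ref{sub}),
$$
k_{n+m}(Su_s)\leq\frac\e4+\frac{\|S\|}m\leq\frac\e2.
$$
If $s$ is any of the infinitely many immediate successors of $s_0$, then
$e_s=u_s-u_{s_0}$. Therefore $k_{n+m+2}(Se_s)\leq\e$, a contradiction.
\end{proof}

To pass from sequences to finite families we use the following substitute for
disjointness. It is modelled on the pairs of functions used by Bourgain
\cite{B83} to prove that $H^\infty$ is a Grothendieck space.

\begin{definition}
\emph{A family $a_1,\dots,a_N$ in $E$ is \emph{detached} if there are operators
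$G_1,\dots,G_N$ on $E$ such that}
\begin{align}
\|ta_j+G_jy\|&\leq\max\{|t|,\|y\|\}&&(t\in\R,\ y\in E,\ 1\leq j\leq N),\label{O1}\\
\Bigl\|\sum_{j\in J}(I-G_j)\Bigr\|&\leq3&&(J\subset\{1,\dots,N\}).\label{O2}
\end{align}
\end{definition}

Notice that $\|a_j\|\leq1$ and $\|G_j\|\leq1$, and that subfamilies of detached
families are detached.

\begin{proposition}\label{uniform}
Suppose $E$ is a dual space and $T$ has dense range. Then for every $\e>0$ there
is $n$ such that each detached family of length $n$ has a member $a$ with
$k_n(a)\leq\e$.
\end{proposition}

\begin{proof}
Call a contraction $R$ on $E$ \emph{$\eta$-large} if for every $n$ there is a
detached family of length $n$ all of whose members satisfy $k_n(Ra)>\eta$. It is
enough to check this for infinitely many $n$. If the Proposition fails for $\e$,
then the identity is $\e$-large.

We claim that if $R$ is $\eta$-large, $0<\eta'<\eta$ and $m\in\N$, then there is
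a pair $(a,G)$ satisfying (\ref{O1}) such that $k_m(Ra)>\eta$ and $RG$ is
$\eta'$-large. Take $N\geq m$ with $3/N<\eta-\eta'$, and a detached family
$a_1,\dots,a_N$, with operators $G_j$, such that $k_N(Ra_j)>\eta$ for all $j$.
Given $n$, take another detached family, of length $nN$, whose members $b$
satisfy $k_{n+N}(Rb)>\eta$. By (\ref{O2}) we have
$\|b-\frac1N\sum_jG_jb\|\leq3/N$, so (\ref{sub}) yields
$$
\eta<\frac3N+\frac1N\sum_{j=1}^Nk_n(RG_jb).
$$
Thus for each $b$ there is $j$ with $k_n(RG_jb)>\eta'$, and some index $j(n)$
serves for at least $n$ of the $b$'s. If $j=j(n)$ for infinitely many $n$, then
the pair $(a_j,G_j)$ proves the claim.

Apply the claim repeatedly, starting from the identity and keeping $\eta$ above
$\e/2$. We get a sequence of pairs $(a_m,G_m)$ satisfying (\ref{O1}) such that
the vectors $y_m=G_1\cdots G_{m-1}a_m$ have $k_m(y_m)>\e/2$. On the other hand,
$$
\Bigl\|\sum_{m=1}^Mt_my_m\Bigr\|
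=\bigl\|t_1a_1+G_1\bigl(t_2a_2+G_2(\cdots)\bigr)\bigr\|\leq\max_m|t_m|.
$$
Since $E$ is a dual space, the weak* sums $\sum_mt_my_m$ define an operator
$S:\ell_\infty\to E$ with $Se_m=y_m$. This contradicts Lemma~\ref{phillips}.
\end{proof}

Let us say that $E$ has \emph{property} (D) if the following holds. For every
operator $\pi$ from $E_\U$ to a Banach space which is not weakly compact there is
$\e>0$ such that, for each $N$, one can find detached families
$a^1_i,\dots,a^N_i$ in $E$ $(i\in\N)$ with $\|\pi[a^j_i]\|>\e$ for
$1\leq j\leq N$.

\begin{corollary}\label{criterion}
Let $E$ be a dual $K$-space with property {\rm(D)}. If $T:X\to E$ is an operator
from a quasi-Banach space and $T^*$ is bounded below, then $T$ is onto.
\end{corollary}

\begin{proof}
By Proposition~\ref{smooth} it suffices to see that $W$ is reflexive. If it is
not, the quotient map $\pi$ is not weakly compact. Take $\e$ from (D), then $n$
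from Proposition~\ref{uniform}, and use (D) with $N=n$. By Lemma~\ref{defect}(a),
for most $i$ we have $k_n(a^j_i)>\e$ for all $j\leq n$, against the choice of $n$.
\end{proof}

\section{$\ell_\infty$ is not a proper envelope \ldots}

\begin{lemma}\label{vnD}
Every von Neumann algebra $E$ has property {\rm(D)}.
\end{lemma}

\begin{proof}
We use Pfitzner's theorem \cite[Theorem 1]{Pf}, which in the commutative case is
Grothendieck's criterion. It says that if a bounded set $\Psi$ in the dual of a
C*-algebra is not relatively weakly compact, then there are $\e>0$ and pairwise
orthogonal self-adjoint contractions $x^1,x^2,\dots$ with
$\sup_{\psi\in\Psi}|\psi(x^j)|>4\e$ for all $j$.

Apply this to the C*-algebra $E_\U$ and to the set of complex functionals whose
real parts lie in the image of the dual unit ball under $\pi^*$. Passing to the
positive or negative part of $x^j$, we obtain pairwise orthogonal positive
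contractions $b^j$ and unimodular scalars $\lambda_j$ with
$\|\pi(\lambda_jb^j)\|>\e$. Finite families of pairwise orthogonal positive
contractions lift through quotient maps of C*-algebras
\cite[Section 10.1]{Lo}. So we may choose representatives for which
$b^1_i,\dots,b^N_i$ are pairwise orthogonal positive contractions for each $i$.

Fix $i$, let $p_j$ be the support projection of $b^j_i$ and put
$G_jy=(1-p_j)y(1-p_j)$. Then (\ref{O1}) holds for the vectors $\lambda_jb^j_i$.
If $p=\sum_{j\in J}p_j$, then
$$
\sum_{j\in J}(y-G_jy)=py+yp-\sum_{j\in J}p_jyp_j,
$$
which gives (\ref{O2}).
\end{proof}

Kalton and Roberts \cite{KR} proved that all $\mathcal L_\infty$-spaces are
$K$-spaces. Hence Corollary~\ref{criterion} applies to commutative von Neumann
algebras, and \emph{Kalton's question on $\ell_\infty$ is answered}.

For the remaining cases of Theorem~\ref{main} we must know that noncommutative
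von Neumann algebras and $H^\infty$ are $K$-spaces. These facts are only tools
here; we prove them because we have no reference to offer. As in \cite{KR}, the
proof rests on expanding graphs.

Fix a sequence of finite groups $V$, with $|V|\to\infty$, each having a list of
$d$ generators $s$ (repetitions are allowed and $d$ is fixed) such that
$$
P=\frac1d\sum_s\tau_s,\qquad\text{where }\tau_sy(v)=y(vs),
$$
has norm at most $1/2$ on the functions of mean zero in $L_2(V)$. The groups
$SL_3(\mathbb Z/p\mathbb Z)$ will do \cite{Lu}. Here $V$ carries the uniform
probability and $\Av$ denotes the mean over $V$. We say that a Banach space $F$
\emph{has a gap} if there is $\gamma>0$ such that
$$
\max_s\|\tau_sy-y\|\geq\gamma\|y\|
$$
for all $V$ in the sequence and all $y\in L_1(V;F)$ with $\Av y=0$.

\begin{lemma}\label{gap}
If $F$ has a gap, then $F^*$ is a $K$-space.
\end{lemma}

\begin{proof}
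Let $x:V\to B_{F^*}$ have mean zero. The functional
$(\tau_sy-y)_s\mapsto\Av\langle x,y\rangle$ is well defined and has norm at most
$1/\gamma$ on a subspace of $\ell_1^d(L_1(V;F))$. Extending it, we find functions
$g_s:V\to\gamma^{-1}B_{F^*}$ such that
$$
x(v)=\sum_s\bigl(g_s(vs^{-1})-g_s(v)\bigr).
$$
Let $f$ be quasi-linear on $F^*$. Then $f(x(v))$ differs from
$\sum_s\bigl(f(g_s(vs^{-1}))-f(g_s(v))\bigr)$ by at most a constant $C$ depending
only on $f,d$ and $\gamma$. The last sum has mean zero, so
$|\Av(f\circ x)|\leq C$.

Now take nonzero $x_1,\dots,x_r\in F^*$ with $\sum_jx_j=0$ and $\sum_j\|x_j\|=1$.
Choose $V$ so large that each $m_j=\lfloor|V|\,\|x_j\|\rfloor$ is positive. Let
$x$ take the value $|V|x_j/(2m_j)$ at $m_j$ points, for each $j$, and vanish
elsewhere. The preceding estimate and homogeneity give
$$
\Bigl|\sum_jf(x_j)\Bigr|\leq2C\sum_j\|x_j\|\qquad\text{whenever }\sum_jx_j=0.
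$$
Consequently
$q(z)=\inf\{\sum_j(f(x_j)+2C\|x_j\|):\sum_jx_j=z\}$
is at least $f(z)-2C\|z\|$, so $q$ is a finite sublinear functional. Any linear
$\ell\leq q$ satisfies $\ell-f\leq2C\|\cdot\|$, and $\ell-f$ is odd.
\end{proof}

The next Lemma is the Mazur map argument of Matou\v sek \cite{Ma} and Ozawa
\cite{Oz}. Together with Lemmas \ref{vnD} and \ref{gap} and
Corollary~\ref{criterion}, it proves Theorem~\ref{main} for all von Neumann
algebras.

\begin{lemma}
The predual $L_1(M)$ of a von Neumann algebra $M$ has a gap.
\end{lemma}

\begin{proof}
For every von Neumann algebra, the map $u|x|\mapsto u|x|^{1/2}$, written in terms
of the polar decomposition, is a uniform homeomorphism from the ball of its
$L_1$-space onto the ball of its $L_2$-space, which is a Hilbert space
\cite{Ra,Ri}. Using this for $\ell_\infty(M)$ we get homeomorphisms $\Phi$ from
the ball of $L_1(V;L_1(M))$ onto that of $L_2(V;L_2(M))$ which act pointwise on
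$V$. All these maps and their inverses have a common increasing modulus of
continuity $\omega$.

Let $\|y\|=1$, $\Av y=0$ and $\gamma=\max_s\|\tau_sy-y\|$. For $\xi=\Phi y$ we have
$\|\xi-\Av\xi\|\leq2\|\xi-P\xi\|\leq2\omega(\gamma)$. The function
$c=\Phi^{-1}(\Av\xi)$ is constant, so
$1=\|y-\Av y\|\leq2\|y-c\|\leq2\omega(2\omega(\gamma))$. This bounds $\gamma$ from
below.
\end{proof}

\section{\ldots\ nor is $H^\infty$ \ldots}

We regard $H^\infty$ as a subalgebra of $L_\infty(\T)$, with normalized Lebesgue
measure; its predual is $L_1/H^1_0$. To finish the proof of Theorem~\ref{main} we
must show that $H^\infty$ has property (D) and that $L_1/H^1_0$ has a gap. Both
facts depend on a supply of approximate idempotents.

An \emph{$\e$-cutoff} for a measurable set $A\subset\T$ is a function
$g\in H^\infty$ such that $|g|\leq\e$ on $A$ and $\dist(g,[0,1])\leq\e$ on $\T$,
almost everywhere. Note that $|g|+|1-g|\leq1+2\e$. The following Lemma is a variant
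of results of Bourgain \cite{B83,B84}, and the proof uses an analytic partition of
unity in the manner of Bourgain and Kislyakov \cite{Ki}.

\begin{lemma}\label{cut}
For every $\e>0$ there is $N=N(\e)$ such that any $N$ disjoint measurable sets
$A_j\subset\T$ have $\e$-cutoffs $g_j$ with $\frac1N\sum_j|1-g_j|\leq\e$ almost
everywhere.
\end{lemma}

\begin{proof}
The $\e$-cutoffs for a set form a nonempty weak* compact convex set, and
$g\mapsto\int|1-g|u$ is convex and weak* lower semicontinuous for each probability
density $u$. By the minimax theorem it suffices to fix $u$ and find cutoffs with
$\frac1N\sum_j\int|1-g_j|u\leq\e$, where $N$ depends only on $\e$.

Take $\Phi\in H^2$ with $\re\Phi=\sqrt u$ on $\T$ and $\Phi(0)$ real. The weight
$w=|\Phi|^2$ is positive almost everywhere, $w\geq u$ and $\int w\leq2$. On the
half-plane $\re z\geq0$, the function $\chi(z)=(1-(1+z)^{-3})^3$ satisfies
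$|\chi(z)|\leq27|z|^3$ and $|1-\chi(z)|\leq7|z|^{-3}$. Hence the $H^\infty$
functions
$$
\phi_k=\chi(2^{-k}\Phi)-\chi(2^{-k-1}\Phi)\qquad(k\in\mathbb Z)
$$
add up to $1$, and $|\phi_k|$ is at most an absolute constant times
$\min\{2^{-k}|\Phi|,2^k/|\Phi|\}^3$. So, for an absolute constant $c\geq1$,
$$
\sum_k\bigl(|\phi_k|+|\phi_k|^{1/2}\bigr)\leq c,\qquad|\phi_k|w\leq c4^k,\qquad
\sum_k4^k|\phi_k|\leq cw.
$$

Fix $0<\eta<1$ and $r\in\N$ with $c\eta+c/r\leq\e$. We first show that for each
measurable $B$ there is $h\in H^\infty$ such that
\begin{equation}\label{rough}
|h|\leq c,\qquad|h|\leq c\eta\ \text{ on }B,\qquad\int|1-h|^2w\leq C_\eta\int_Bw.
\end{equation}
Let $B_k=B\cap\{|\phi_k|>\eta^2\}$, and let $o_k$ be the outer function with modulus
$\eta$ on $B_k$ and $1$ elsewhere, normalized by $o_k(0)=\eta^{|B_k|}$. Then
$\int|1-o_k|^2\leq2-2o_k(0)\leq2|B_k|\log(1/\eta)$. Put $h=\sum_k\phi_ko_k$. On $B$
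we have $|\phi_ko_k|\leq\eta(|\phi_k|+|\phi_k|^{1/2})$, so the first two estimates
hold. Also $|1-h|^2\leq c\sum_k|\phi_k||1-o_k|^2$, and therefore
$$
\int|1-h|^2w\leq2c^2\log(1/\eta)\sum_k4^k|B_k|
\leq2c^3\eta^{-2}\log(1/\eta)\int_Bw.
$$

Next, given a set $A$, put $B^1=A$. For $1\leq l\leq r$ let $h_l$ satisfy
(\ref{rough}) for $B^l$, and put $B^{l+1}=B^l\cup\{|1-h_l|>\eta\}$. At almost every
point, once some $h_l$ is farther than $\eta$ from $1$ all the later ones are within
$c\eta$ of $0$. So at most one of the $h_l$ is farther than $c\eta$ from $\{0,1\}$,
and $g=\frac1r\sum_lh_l$ is an $\e$-cutoff for $A$. Since
$\int_{B^{l+1}}w\leq(1+C_\eta\eta^{-2})\int_{B^l}w$, we get
$\int|1-g|^2w\leq C\int_Aw$, with $C$ depending only on $\e$.

Doing this for each $A_j$ we obtain $\frac1N\sum_j\int|1-g_j|^2u\leq2C/N$, and any
$N\geq2C/\e^2$ works.
\end{proof}

\begin{lemma}
The space $E=H^\infty$ has property {\rm(D)}.
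\end{lemma}

\begin{proof}
The ultrapower $E_\U$ is a subalgebra of $(L_\infty)_\U=C(\mathscr K)$. The compact
space $\mathscr K$ is totally disconnected, and finitely many disjoint clopen
subsets of it can be represented by sequences of disjoint measurable sets.

Suppose $\|\pi\|\leq1$ and $\pi$ is not weakly compact. Choose $\psi_n$ of norm at
most one such that $(\pi^*\psi_n)$ has no weakly convergent subsequence. Write
$\pi^*\psi_n=\re\mu_n$ on $E_\U$, where the $\mu_n$ are complex measures on
$\mathscr K$ of norm at most one. They are all absolutely continuous with respect
to some probability $\lambda$. By the subsequence splitting lemma in $L_1(\lambda)$
we may assume $\mu_n=\nu_n+\sigma_n$, where the densities of the $\nu_n$ are
uniformly integrable and the $\sigma_n$ are mutually singular, with
$\|\sigma_n\|\leq1$. The restrictions of the $\sigma_n$ to $E_\U$ have no norm null
subsequence. So, discarding finitely many terms, there are $\e>0$ and $f_n$ in the
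ball of $E_\U$ with $\re\sigma_n(f_n)>2\e$ for all $n$.

Let $0<\delta<1$ and let $J\subset\N$ be infinite. We claim that there are $n\in J$,
an infinite set $J'\subset J$ and $h\in E_\U$, whose representatives satisfy
$|h|+|1-h|\leq1+2\delta$, such that
$$
\int|1-h|\,d|\sigma_n|\leq3\delta,\qquad
\int|h|\,d(\lambda+|\sigma_m|)\leq2\delta\quad(m\in J').
$$
Indeed, take $N(\delta)$ indices $n\in J$, and disjoint clopen sets carrying all but
$\delta$ of the corresponding measures $|\sigma_n|$. Apply Lemma~\ref{cut} in each
coordinate, and for each of the resulting cutoffs $g$ put $h=1-g$. All these $h$
satisfy the first inequality, and the average of their moduli is at most $\delta$.
So for each $m$ one of them satisfies the second inequality, and one of them does so
for infinitely many $m\in J$.

Given $N$, apply the claim $N$ times, each time inside the preceding set $J'$. We
obtain $n_1,\dots,n_N$ and $h_1,\dots,h_N$. Put
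$$
q_j=h_j\prod_{l<j}(1-h_l),\qquad\rho=(1+2\delta)^N.
$$
The functions $q_1,\dots,q_N$ and $\prod_{l\leq N}(1-h_l)$ add up to $1$, and their
moduli add up to at most $\rho$. Thus, in every coordinate,
$$
\sum_j|q_j|\leq\rho,\qquad|q_j|+|1-q_j|\leq\rho.
$$
Let $a^j=q_jf_{n_j}/\rho$, the $f_n$ being represented in $B_E$, and let $G_j$ be
multiplication by $(1-q_j)/\rho$. Then (\ref{O1}) holds in every coordinate, and so
does (\ref{O2}) if $\delta$ is so small that $N(1-1/\rho)\leq2$.

Finally, $|q_j|\leq\rho|h_j|$ and $|1-q_j|\leq\rho(|1-h_j|+\sum_{l<j}|h_l|)$, whence
$$
\int|q_j|\,d\lambda\leq2\rho\delta,\qquad\int|1-q_j|\,d|\sigma_{n_j}|\leq3N\rho\delta.
$$
By uniform integrability, the first estimate makes $\sup_n\int|q_j|\,d|\nu_n|$ as
small as we please when $\delta$ is small. So
$\|\pi a^j\|\geq\re\mu_{n_j}(a^j)>\e$ for all $j\leq N$, if $\delta$ is small enough.
\end{proof}

\begin{lemma}
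The space $F=L_1/H^1_0$ has a gap.
\end{lemma}

\begin{proof}
Let $\e=1/100$. To each $R\geq1$ associate the number $N=N(\e/R)$ of
Lemma~\ref{cut}, then $R'>R$ with $4N^2/R'\leq\e$, and then $m\in\N$ with
$4^{-m}\leq1/R'$ and $2^{1-m}R\leq\e$. Define $R_1=1$ and $R_{l+1}=R_l'$.

Let $y\in L_1(V;F)$ have norm one and mean zero, and put
$\gamma=\max_s\|\tau_sy-y\|$. Write $y=\langle f\rangle$, where
$f\in L_1(V\times\T)$ has norm at most $2$ and the brackets denote the class in
$L_1(V;F)$. Let $w(z)=\Av|f(\cdot,z)|$. For some $R$ among $R_1,\dots,R_{200}$ the
integral of $|f|$ over $\{Rw<|f|\leq R'w\}$ is at most $\e$. Fix this $R$, together
with its $N,R',m$, and put
$$
f'=f1_{\{|f|\leq Rw\}},\qquad f''=f1_{\{|f|>R'w\}},\qquad\xi=|f''|^{1/2}.
$$

For each $z$ the support of $\xi(\cdot,z)$ has probability at most $1/R'$. Hence
$\|\Av\xi\|_2^2\leq\|\xi\|_2^2/R'$ and
$\|P^m\xi\|_2^2\leq(1/R'+4^{-m})\|\xi\|_2^2\leq4/R'$. If $t,t'$ are independent
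products of $m$ random generators, the expectation of
$\int\tau_t\xi\,\tau_{t'}\xi$ is $\|P^m\xi\|_2^2$. So there are products
$t_1,\dots,t_N$ of $m$ generators with
$$
\sum_{j\neq l}\int\tau_{t_j}\xi\,\tau_{t_l}\xi\leq\e.
$$
The sets $A_j=\{\tau_{t_j}\xi>\tau_{t_l}\xi\text{ for all }l\neq j\}$ are disjoint,
and the integral of $|\tau_{t_j}f''|$ off $A_j$ is at most $\e$. Applying
Lemma~\ref{cut} to their sections, for each $v\in V$, we get $(\e/R)$-cutoffs $g_j$.
For some $j$, the function $g=g_j$ satisfies
$$
\int|1-g|(|f|+Rw)\leq\frac\e R(2+2R)\leq4\e.
$$
With $\tau=\tau_{t_j}$ we have
$$
y-\langle\tau f'\rangle
=\langle(1-g)(f-\tau f')\rangle+g(y-\tau y)+\langle g\,\tau(f-f')\rangle.
$$
The first term has norm at most $4\e$. Since $|g|\leq2$, the second has norm at most
$2m\gamma$. The third has norm at most $6\e$, because each of $\tau(f-f'-f'')$,
$1_{A_j}\tau f''$ and $(1-1_{A_j})\tau f''$ contributes at most $2\e$.

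Now apply $P^m-\Av$, an operator of norm at most $2$. We have
$\|(P^m-\Av)y\|=\|P^my\|\geq1-m\gamma$. On the other hand $|\tau f'|\leq Rw$, and
estimating in $L_2(V)$ for each $z$ gives
$\|(P^m-\Av)\tau f'\|_1\leq2^{1-m}R\leq\e$. Therefore
$$
1-m\gamma\leq\e+2(10\e+2m\gamma),
$$
and so $\gamma\geq1/(10m)$. Since $m$ is one of $200$ numbers fixed in advance, this
proves the Lemma and completes the proof of Theorem~\ref{main}.
\end{proof}

\section{\ldots\ but a Grothendieck ideal of $\ell_\infty$ can be}

Every Banach space $E$ admitting a surjection $Q:E\to c_0$ is a proper envelope. To
see this, let $X_0\subset c_0$ be Kalton's example \cite{K86} and give
$X=Q^{-1}(X_0)$ the quasi-norm $\|y\|+\|Qy\|_{X_0}$. Then $X$ is dense in $E$, and it
is not locally convex because $X_0$ is a quotient of it. A bounded functional on $X$
agrees on $\ker Q$ with a member of $E^*$, and the difference factors through $X_0$.
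So $X^*=E^*$ and $\co X$ is isomorphic to $E$. By Sobczyk's theorem, this applies to
the disc algebra and to all infinite dimensional separable C*-algebras.

The spaces in Theorem~\ref{main} are Grothendieck spaces (weak* null sequences in
their duals are weakly null), which rules out such quotients. One might suspect that
nothing else matters, at least for C*-algebras. This is not so.

\begin{proposition}
There is a closed ideal of $\ell_\infty$ which is both a Grothendieck space and a
proper envelope.
\end{proposition}

\begin{proof}
We use the sets of Talagrand \cite{Ta} which underlie the examples in
\cite{K86,CCP}; related ideals are studied in \cite{SZ}. Let $\Omega_k$ be the family
of $k$-element subsets of $\{1,\dots,2k\}$, and let
$A_{k,j}=\{\omega\in\Omega_k:j\in\omega\}$ for $j\leq2k$. Each point of $\Omega_k$
lies in exactly half of these sets, but no $k$ of them cover $\Omega_k$. For a subset
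$A$ of the disjoint union $\Omega=\bigcup_k\Omega_k$, let $c_k(A)$ be the least number
of sets $A_{k,j}$ needed to cover $A\cap\Omega_k$. Put
$$
\mathscr I=\{A:c_k(A)=o(\sqrt k)\},\qquad
\mathscr D=\{A\in\mathscr I:c_k(A)\leq\sqrt k\text{ for all }k\}.
$$
Let $E$ be the closure in $\ell_\infty(\Omega)$ of the space $E_0$ of bounded functions
with support in $\mathscr I$. Let $X$ be the space of functions for which
$$
\|f\|_X=\inf\Bigl\{\Bigl(\sum_{j=1}^\infty\sqrt{t_j}\Bigr)^2:
|f|\leq\sum_{j=1}^\infty t_j1_{D_j},\ t_j\geq0,\ D_j\in\mathscr D\Bigr\}
$$
is finite. This is a quasi-Banach lattice contained in $E$, with
$\|f\|_\infty\leq\|f\|_X$.

Let $f\in E_0$, with $|f|\leq1$. For large $k_0$, the part of $f$ on the blocks with
$k>k_0$ belongs to $B_X$. The remaining part is twice the average of the functions
$f1_D\in B_X$, where $D=\bigcup_{k\leq k_0}A_{k,j_k}$ and the $j_k$ are arbitrary. So
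$E_0\subset X$, and on $E_0$ the envelope norm lies between $\|\cdot\|_\infty$ and
$3\|\cdot\|_\infty$. As $E_0$ is dense in both $X$ and $E$, the space $\co X$ is
isomorphic to $E$.

If $\|1_{\Omega_k}\|_X<M$, then $1_{\Omega_k}\leq\sum_jMj^{-2}1_{D_j}$ for some
$D_j\in\mathscr D$. The first $m=\lfloor\sqrt k\rfloor$ of these sets miss a point of
$\Omega_k$, whence $M\geq m$. Thus $X$ is not locally convex.

It remains to see that $E$ is a Grothendieck space. Given $A_1,A_2,\dots$ in
$\mathscr I$, we can delete a finite set from each $A_l$ so that
$c_k(A_l)\leq2^{-l}\sqrt k$ for all $k$; then their union is in $\mathscr I$. Now let
$(\mu_n)$ be weak* null in $E^*$. Each $\mu_n$ is a measure on $\beta\Omega$ carried by
the closures of countably many members of $\mathscr I$. So there is $A\in\mathscr I$
such that $\mu_n=\nu_n+\alpha_n$, with $\nu_n\in\ell_\infty(A)^*$ and
$\alpha_n\in\ell_1(\Omega\setminus A)$. Both sequences are weak* null, and $(\nu_n)$ is
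weakly null because $\ell_\infty(A)$ is a Grothendieck space.

Suppose $\|\alpha_n\|>\e>0$ along a subsequence. As $\alpha_n\to0$ coordinatewise, we
may assume that $\alpha_n$ is supported, up to an error tending to zero in norm, on the
blocks $\Omega_k$ with $k\in J_n$, where the finite sets $J_n$ are disjoint. For
$k\in J_n$ choose a set $A_{k,j}$ carrying at least half of $|\alpha_n|(\Omega_k)$. Let
$f$ be the sign of $\alpha_n$ on these sets, and zero elsewhere. Then $f\in E_0$ and
$\liminf_n\alpha_n(f)\geq\e/2$, a contradiction. Hence $\|\alpha_n\|\to0$.
\end{proof}

Restricting $X$ to $\Omega_k$ and adding $\ell_\infty$ we obtain $\frac12$-normed spaces
whose envelopes are $3$-isomorphic to $\ell_\infty$ and for which $\|\delta^{-1}\|$ is
arbitrarily large. So Theorem~\ref{main} has no quantitative version.

\section{Bad $\e$-convex functions and uniform boundedness}

A function $f$ on a convex set $D$ is $\e$-convex if
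$f(tx+(1-t)y)\leq tf(x)+(1-t)f(y)+\e$ for $x,y\in D$ and $0\leq t\leq1$. It is
approximable if its uniform distance to some convex function is finite. Hyers and Ulam
\cite{HU} proved that this always happens when $D$ has finite dimension. The converse is
conjectured in \cite[Section 5]{CCP}, and Question 1 of that paper is the case where $D$
is the ball of a B-convex space. The closest earlier result is that of Dilworth, Howard
and Roberts \cite{DHR}, who found non-approximable functions on the whole of any
infinite dimensional normed space. Theirs are Lipschitz, hence approximable on balls.

\begin{theorem}
\begin{itemize}
\item[(a)] Every infinite dimensional convex set carries a $1$-convex function which is
not approximable.
\item[(b)] Every infinite dimensional Banach space carries a locally Lipschitz
$1$-convex function which is not approximable on the unit ball.
\end{itemize}
\end{theorem}

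\begin{proof}
As in \cite{DHR,CCP}, we start from the entropy $H(t)=-\sum_jt_j\log_2t_j$, which is
$1$-convex on probability vectors. If $v_1,\dots,v_n$ are affinely independent points of
a normed space, then
$$
h(x)=\min_t\Bigl\{H(t)+L\Bigl\|x-\sum_jt_jv_j\Bigr\|\Bigr\}
$$
is Lipschitz and $1$-convex, and it vanishes at each $v_j$. By compactness, its value at
the barycentre of the $v_j$ is at least $\log_2n-1$ if $L$ is large. We call such a
function a bump on the $v_j$. In each case we construct a function $f$ which, for every
$n$, takes a common value at $n$ points and exceeds that value by at least $\log_2n-1$
at their barycentre. Such an $f$ is not approximable. We use the fact that a finite
valued supremum of $1$-convex functions is $1$-convex.

(a) Choose linearly independent points $v_{n,j}$ $(1\leq j\leq n)$ in the set, and extend
them to a Hamel basis of the ambient space. Let $P_n$ be the coordinate projection onto
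the span of $v_{n,1},\dots,v_{n,n}$. On this span take a bump on these points, and add an
affine function vanishing at them so that the sum $g_n$ has $g_n(0)=0$. For each $x$ only
finitely many $P_nx$ are nonzero, so $f=\sup_ng_n\circ P_n$ is finite. It vanishes at all
the $v_{n,j}$ and is at least $\log_2n-1$ at the $n$-th barycentre.

(b) By the Josefson--Nissenzweig theorem there is a weak* null sequence of norm one
functionals. Choose inductively a subsequence $(u_n)$, and affinely independent points
$v_{n,1},\dots,v_{n,n}$ in the unit ball, such that $u_n(v_{n,j})=1/2$ and
$u_n(v_{l,j})\leq1/4$ for $l<n$. Let $h_n$ be a bump on the $v_{n,j}$ and define
recursively
$$
g_n=h_n+c_n+M_n(u_n-1/2).
$$
Here $c_n\geq0$ is an upper bound for $g_1,\dots,g_{n-1}$ on the unit ball, and $M_n$ is
so large that $g_n(x)\leq0$ whenever $\|x\|\leq n$ and $u_n(x)\leq1/4$. On any ball of
radius $1/8$ all but finitely many $g_n$ are nonpositive, so
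$f=\sup\{0,g_1,g_2,\dots\}$ is locally Lipschitz. It equals $c_n$ at each $v_{n,j}$ and is
at least $c_n+\log_2n-1$ at their barycentre.
\end{proof}

Finally, a function is $\e$-Jensen if it satisfies the inequality defining $\e$-affinity
for $t=1/2$. The following statement is proved in \cite[Theorems 3 and 4]{CCP} for thick
sets, that is, for convex sets having an algebraically interior point in their linear
span. The authors ask whether that hypothesis is needed.

\begin{theorem}
Let $D$ be any convex set. Suppose every approximately affine (respectively, Jensen)
function on $D$ is at finite uniform distance from an affine (respectively, Jensen) one.
Then there is $C$ such that every $\e$-affine (respectively, $\e$-Jensen) function on $D$
is within $C\e$ of an affine (respectively, Jensen) one.
\end{theorem}

\begin{proof}
We treat the affine case; the other is identical. We may assume $0\in D$, so that $D$ is
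contained in the thick set $D-D$. If $x-y=x'-y'$ with $x,y,x',y'\in D$, then
$(x+y')/2=(x'+y)/2$. So, for $\e$-affine $f:D\to\R$,
\begin{equation}\label{rep}
|(f(x)-f(y))-(f(x')-f(y'))|\leq4\e.
\end{equation}
In particular an affine $a$ on $D$ induces an affine function
$\tilde a(x-y)=a(x)-a(y)$ on $D-D$.

Let $g$ be $\e$-affine on $D-D$. Comparing two expressions of $x/2$ as a midpoint we get
$|g(x-y)+g(y)-g(x)-g(0)|\leq4\e$ for $x,y\in D$. Hence, if $a$ is at finite distance from
$g|_D$, then $\tilde a$ is at finite distance from $g$. Thus $D-D$ inherits the
hypothesis, and by \cite{CCP} it satisfies the conclusion with some constant $C_0$.

Now let $f$ be $\e$-affine on $D$. For each $z\in D-D$ fix a representation $z=x-y$, with
$y=0$ if $z\in D$, and put $g(z)=f(x)-f(y)$. By (\ref{rep}), $g$ is $6\e$-affine. Since
$f=g+f(0)$ on $D$, we can take $C=6C_0$.
\end{proof}

\begin{thebibliography}{99}

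\bibitem{B83} J. Bourgain, \emph{$H^\infty$ is a Grothendieck space}, Studia Math.
\textbf{75} (1983), 193--216.

\bibitem{B84} J. Bourgain, \emph{New Banach space properties of the disc algebra and
$H^\infty$}, Acta Math. \textbf{152} (1984), 1--48.

\bibitem{CCP} F. Cabello S\'anchez, J. M. F. Castillo and P. L. Papini, \emph{Seven views
on approximate convexity and the geometry of $K$-spaces}, J. London Math. Soc.
\textbf{72} (2005), 457--477. Numbering as in arXiv:math/0505291.

\bibitem{DHR} S. J. Dilworth, R. Howard and J. W. Roberts, \emph{On the size of
approximately convex sets in normed spaces}, Studia Math. \textbf{140} (2000), 213--241.

\bibitem{GM} M. Gonz\'alez and A. Mart\'{\i}nez-Abej\'on, \emph{Tauberian operators on
$L_1(\mu)$ spaces}, Studia Math. \textbf{125} (1997), 289--303.

\bibitem{HU} D. H. Hyers and S. M. Ulam, \emph{Approximately convex functions}, Proc.
Amer. Math. Soc. \textbf{3} (1952), 821--828.

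\bibitem{JNST} W. B. Johnson, A. B. Nasseri, G. Schechtman and T. Tkocz, \emph{Injective
Tauberian operators on $L_1$ and operators with dense range on $\ell_\infty$}, Canad.
Math. Bull. \textbf{58} (2015), 276--280.

\bibitem{K78} N. J. Kalton, \emph{The three space problem for locally bounded
$F$-spaces}, Compositio Math. \textbf{37} (1978), 243--276.

\bibitem{K86} N. J. Kalton, \emph{Banach envelopes of non-locally convex spaces}, Canad.
J. Math. \textbf{38} (1986), 65--86.

\bibitem{KL} N. J. Kalton and A. E. Litvak, \emph{Quotients of finite-dimensional
quasi-normed spaces}, arXiv:math/0104120.

\bibitem{KPR} N. J. Kalton, N. T. Peck and J. W. Roberts, \emph{An $F$-space sampler},
Cambridge University Press, 1984.

\bibitem{KR} N. J. Kalton and J. W. Roberts, \emph{Uniformly exhaustive submeasures and
nearly additive set functions}, Trans. Amer. Math. Soc. \textbf{278} (1983), 803--816.

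\bibitem{Ki} S. V. Kislyakov, \emph{Bourgain's analytic projection revisited}, Proc.
Amer. Math. Soc. \textbf{126} (1998), 3307--3314.

\bibitem{Lo} T. A. Loring, \emph{Lifting solutions to perturbing problems in
C*-algebras}, Fields Institute Monographs 8, Amer. Math. Soc., 1997.

\bibitem{Lu} A. Lubotzky, \emph{Discrete groups, expanding graphs and invariant
measures}, Birkh\"auser, 1994.

\bibitem{Ma} J. Matou\v sek, \emph{On embedding expanders into $\ell_p$ spaces}, Israel
J. Math. \textbf{102} (1997), 189--197.

\bibitem{Oz} N. Ozawa, \emph{A note on non-amenability of $B(\ell_p)$ for $p=1,2$},
Internat. J. Math. \textbf{15} (2004), 557--565.

\bibitem{Pf} H. Pfitzner, \emph{Weak compactness in the dual of a C*-algebra is
determined commutatively}, Math. Ann. \textbf{298} (1994), 349--371.

\bibitem{Ph} R. R. Phelps, \emph{Convex functions, monotone operators and
differentiability}, 2nd ed., Lecture Notes in Math. 1364, Springer, 1993.

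\bibitem{Ra} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces}, J.
Operator Theory \textbf{48} (2002), 41--68.

\bibitem{Ri} \'E. Ricard, \emph{H\"older estimates for the noncommutative Mazur maps},
Arch. Math. \textbf{104} (2015), 37--45.

\bibitem{SZ} D. Sobota and T. \.Zuchowski, \emph{The Nikodym and Grothendieck properties
of Boolean algebras and rings related to ideals}, arXiv:2510.19744.

\bibitem{Ta} M. Talagrand, \emph{A simple example of a pathological submeasure}, Math.
Ann. \textbf{252} (1980), 97--102.

\bibitem{V} R. Vershynin, \emph{Absolutely representing systems, uniform smoothness, and
type}, arXiv:math/9804044.

\bibitem{Wh} R. Whitley, \emph{Projecting $m$ onto $c_0$}, Amer. Math. Monthly
\textbf{73} (1966), 285--286.

\end{thebibliography}

\end{document}
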